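# Strong comparison and interior regularity for Hessian equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every convex, orthogonally invariant equation $D^2u\in\partial F$, we prove that the strong comparison principle is equivalent to interior $C^2$ regularity of all viscosity solutions, and to an interior Hessian estimate. For strictly elliptic equations we identify the singular set of every solution. We then give integral tests for regularity. They yield explicit necessary and sufficient conditions for all such equations in the plane, for all equations of Monge–Ampère type, and for all convex branches of $\sum c_i\sigma_i(D^2u)=0$.

## 1. Introduction

Let $n\ge2$. Throughout, $F$ is a nonempty, proper, closed, convex, $O(n)$-invariant set of symmetric $n\times n$ matrices, with $A+A'\in F$ whenever $A\in F$ and $A'\ge0$. Equivalently, $F=\{A:\lambda(A)\in\Sigma\}$, where $\Sigma\subset\mathbb R^n$ is closed, convex and symmetric, and $\Sigma+[0,\infty)^n\subset\Sigma$. A *solution* is a continuous viscosity solution of
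$$D^2u\in\partial F .$$
This includes the concave equations $f(\lambda(D^2u))=\text{const}$ of Caffarelli–Nirenberg–Spruck [3]. We assume no smoothness, homogeneity or growth condition.

*Strong comparison* means that a subsolution lying below a supersolution on a connected open set, and touching it, coincides with it.

### Previous results

Harvey and Lawson [12] gave an integral test for the strong maximum principle and a sufficient condition for strong comparison. They asked when that condition is necessary. For convex $F$ it amounts to uniform ellipticity.

Smooth Dirichlet data on suitably convex domains give classical solutions in great generality [3, 19, 24]. Purely interior regularity has been settled for particular families.

- It holds for $\det D^2u=1$ when $n=2$ (Heinz [13]) and fails when $n\ge3$ (Pogorelov [20]). It fails for $\sigma_d=1$ when $d\geq3$ (Urbas [25]).
- It holds for the special Lagrangian equation at critical and supercritical phase (Wang–Yuan [26]).
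- It holds for $\sigma_2=1$. This is due to Warren–Yuan [27] for $n=3$, Shankar–Yuan [22] for $n=4$, and Li–Wu [15] for all $n$.
- For $\sigma_d/\sigma_l=1$ it fails when $d-l\ge3$ (Lu [17]). It holds when $d-l\le2$ (Qiu–Yan [21], Li–Wu [15]).

Pogorelov-type estimates for sums of Hessian operators appear in [5]. I know of no earlier characterization of either strong comparison or interior regularity for general $F$. (The 2026 preprint *A new approach to interior estimates for fully nonlinear elliptic equations*, cited in [10], was not available to me.)

### New results

For $1\le k<n$, let $\Sigma_k$ be the closure of the projection of $\Sigma$ to $\mathbb R^k$. Let $F^\infty\supset F$ be the set of matrices whose $n-1$ smallest eigenvalues form a point of $\Sigma_{n-1}$. Call $F$ *strictly elliptic* if $F\subset\operatorname{Int}F^\infty$.

For a solution $u\in C(\overline B)$ on a ball $B$, let $u^\infty\geq u$ solve $D^2u^\infty\in\partial F^\infty$ with the same boundary values. Put $u^\infty=+\infty$ if $F^\infty$ contains all matrices. For the Monge–Ampère equation, $u^\infty$ is the convex envelope of the boundary values.

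**Theorem 1.** *The following are equivalent.*

1. *Strong comparison holds.*
2. *Every solution is $C^2$.*
3. *For each $M$ there are $C,\alpha>0$ such that $\|u\|_{C^{2,\alpha}(B_{1/2})}\le C$ for every solution on $B_1$ with $|u|\le M$.*
4. *$u<u^\infty$ in $B$, for every ball $B$ and every solution $u\in C(\overline B)$.*

We call $F$ **regular** if these conditions hold.

**Theorem 2.** *Let $F$ be strictly elliptic and let $u\in C(\overline B)$ be a solution. The set of points of $B$ near which $u$ is not $C^2$ is exactly $\{u=u^\infty\}\cap B$. It has measure zero.*

Write $\mathbf 1=(1,\dots,1)$. For $a\in\partial\Sigma_k$ and $s,\Lambda>0$, define
$$h_a(s)=\inf\{t\ge0:\ (a+s\mathbf 1,\ st^2,\ t,\dots,t)\in\Sigma\},$$
$$g_{k,\Lambda}(s)=\inf\{t\ge0:\ (a+s\mathbf 1,\ t,\ \Lambda/s,\dots,\Lambda/s)\in\Sigma\text{ for some }a\in\partial\Sigma_k,\ |a|\le\Lambda\}.$$
The last entry is repeated $n-k-1$ times, and $\inf\emptyset=\infty$.

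**Theorem 3.**

(a) *If $\int_{0^+}g_{k,\Lambda}(s)\,ds=\infty$ for all $k$ and $\Lambda$, then $F$ is regular.*

(b) *If $\int_{0^+}h_a(s)\,ds<\infty$ for some $k$ and some $a\in\partial\Sigma_k$, then some solution is not $C^1$.*

**Theorem 4.** *Suppose $\Sigma_{n-1}=[0,\infty)^{n-1}$ (Monge–Ampère type). Let $h=h_a$ with $k=1$ and $a=0$. Then $F$ is regular if and only if $\int_{0^+}h(s)\,ds=\infty$.*

This settles every equation in the plane. There, either $\Sigma_1=\mathbb R$ and Theorem 3(a) applies, or Theorem 4 applies after adding a multiple of $|x|^2$ to $u$. For example, a planar equation that reads $\lambda_{\min}\lambda_{\max}(\log\lambda_{\max})^\gamma=1$ for large $\lambda_{\max}$ is regular exactly when $\gamma\le2$.

**Theorem 5.** *Let $P=\sum_{i=0}^dc_i\sigma_i$ with $c_d>0$ and $1\le d\le n$. Suppose $\operatorname{Int}\Sigma$ is a component of $\{P>0\}$. Put $p(x)=P(x\mathbf 1)$, and let $x_j$ be the largest real root of $p^{(j)}$. Then $F$ is regular if and only if*
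$$x_0>x_1>\dots>x_{d-1}.$$

Theorem 5 contains the regularity statements in all four items listed above. It also shows, for instance, that $\sigma_d+\sigma_{d-1}=1$ is regular exactly when $d\le3$.

Outside the classes of Theorems 4 and 5, the two tests of Theorem 3 leave borderline cases undecided. Section 8 exhibits a singular solution in this range.

### Sources of the methods

Lemma 7 adapts the Ishii–Lions method [14]. Lemma 8 follows a computation of Chou–Wang [4], with barriers that are subsolutions in the sense of Guan and Székelyhidi [9, 23]. The limiting equation $F^\infty$ goes back to Trudinger [24]. The almost-everywhere argument follows [22]. For $\sigma_2$, Li–Wu [15] combined the Chou–Wang estimate with a propagation argument.

Section 5 uses occupation measures, as in stochastic control [7]. They allow us to play tangential second derivatives against normal ones, as Mooney [18] did for convex solutions of $\sigma_2=1$, without knowing the geometry of the singular set. The root sequence $(x_j)$ appears in the convexity theory of Lin and Fang–Ma [6, 16].

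## 2. Preliminaries

Write $N\cdot A=\operatorname{tr}(NA)$. Let $\mathcal N=\{N\ge0:\operatorname{tr}N=1\}$, and let $\mathcal N_0$ be the compact set of singular matrices in $\mathcal N$. The function
$$\beta(N)=\inf_{A\in F}N\cdot A\in[-\infty,\infty)$$
is upper semicontinuous. Our equation is $\mathbf F(D^2u)=0$, where
$$\mathbf F(A)=\max\{t:A-tI\in F\}=\min_{N\in\mathcal N}\big(N\cdot A-\beta(N)\big).$$

Averaging over coordinate reflections shows:
$$\text{the diagonal of any }A\in F,\text{ in any orthonormal basis, lies in }\Sigma. \tag{1}$$
Hence $\beta(\operatorname{diag}(\nu,0))=\inf_{a\in\Sigma_k}\nu\cdot a$ for $\nu\in\mathbb R^k$. The minimum of $N\cdot A$ over the conjugates of $N$ pairs their eigenvalues in opposite orders. So $F^\infty$ is defined by the inequalities $N\cdot A\ge\beta(N)$ with $N\in\mathcal N_0$, and
$$\operatorname{Int}F^\infty=\{A:\ N\cdot A>\beta(N)\text{ for all }N\in\mathcal N_0\}. \tag{2}$$

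Call $N\in\mathcal N$ *active* at $A\in\partial F$ if $N\cdot A=\beta(N)$. Strict ellipticity says that all active matrices are positive definite. By compactness, they are then uniformly positive definite for bounded $A$.

We use standard viscosity theory, the linear maximum principles [8], and the following results.

- Weak comparison holds, and the Dirichlet problem on a ball with continuous data has a unique continuous solution [11]. This applies to $F$, and to $F^\infty$ when it is proper.
- Solutions of concave uniformly elliptic equations $G(D^2u)=0$ satisfy interior $C^{2,\alpha}$ estimates, and are smooth if $G$ is smooth (Evans–Krylov and Schauder; see [2]).
- The gradient of a subharmonic function is differentiable in the $L^1$ sense almost everywhere [1].

In Sections 2–4 we add a multiple of $|x|^2$ to arrange $0\in\partial F$. Then $\mathbf F(A)\le\operatorname{tr}A/n$ by averaging over $O(n)$, so solutions are subharmonic.

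Let $\mathbf F_\epsilon$ be the mollification of $\mathbf F$ by a radial kernel supported in $\{|A|\le\epsilon\}$. Set
$$G_\epsilon(A)=(1-\epsilon)\big(\mathbf F_\epsilon(A)-\mathbf F_\epsilon(0)\big)+\epsilon\operatorname{tr}A/n .$$
These operators are smooth, concave, invariant and uniformly elliptic, and they converge locally uniformly to $\mathbf F$. Also $G_\epsilon(0)=0$, $DG_\epsilon\in\mathcal N$, and $\mathbf F(A)-\epsilon\le G_\epsilon(A)\le\operatorname{tr}A/n$. If $G_\epsilon(A)=0$ and $N=DG_\epsilon(A)$, concavity gives
$$N\cdot A\le0,\qquad N\cdot A\le\beta(N)+\epsilon. \tag{3}$$

**Lemma 6.** *Let $u\in C(\overline B)$ be a solution. The solutions of $G_\epsilon(D^2u_\epsilon)=0$ with the same boundary values converge uniformly to $u$. The mollification of $u$ by any smooth probability kernel has Hessian in $F$.*

*Proof.* Take $B=B_R(0)$. By comparison, $u_\epsilon$ lies above $u+\epsilon(|x|^2-R^2)/2$ and below the harmonic extension of $u|_{\partial B}$. The upper relaxed limit of $u_\epsilon$ is therefore an $F$-subsolution with the boundary values of $u$, so it is at most $u$. This proves uniform convergence.

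By concavity, mollifications of $u_\epsilon$ are $G_\epsilon$-subsolutions. Let $\epsilon\to0$. ∎

## 3. Two estimates

**Lemma 7.** *Every solution on $B_R$ satisfies $\operatorname{Lip}(u;B_{R/2})\le C_nR^{-1}\sup|u|$. The same holds for solutions of $G_\epsilon(D^2u)=0$.*

*Proof.* By Lemma 6 and scaling, it suffices to bound $|Du(0)|$ for a smooth solution of $G(D^2u)=0$ on $\overline B_2$ with $|u|\le1$. Here $G$ is any smooth concave invariant operator with $G(0)=0$ and $DG\in\mathcal N$. Constants in this proof depend only on $n$.

Put $\zeta=1-|y|^2$, $\psi=K\zeta^{-4}+u(y)$ and $\omega(r)=r-r^{5/4}/2$. It is enough to show that, for large $K$,
$$u(y+z)-u(y)-\omega(|z|)\psi(y)\le0\qquad(|y|<1,\ |z|\le1).$$
Otherwise this function has a positive maximum at some $(y,z)$, with $z=re$, $|e|=1$ and $0<r\le8\zeta^4/K$. Thus $r$ is small and $\zeta^{-1}\le r^{-1/4}$.

Let $X=D^2u(y+z)$, $Y=D^2u(y)$, $N=DG(Y)$ and $b=N\cdot Y\le0$. The first-order conditions give $|Du(y)|\le\psi+r|D\psi|$. Hence
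$$|D\psi|\le C\psi r^{-1/4},\qquad D^2\psi\le Y+C\psi r^{-1/2}I .$$
Varying $z$, and using $\operatorname{tr}X\ge0$, gives
$$X(e,e)\le-c\psi r^{-3/4},\qquad |X|\le C\psi/r. \tag{4}$$

By concavity and invariance, $N\cdot R^TXR\ge b$ for every $R\in O(n)$. Varying $y$ gives $0\le N\cdot X-b\le\omega\,(b+C\psi r^{-1/2})$. Therefore
$$N\cdot R^TXR\ge b\ge-C\psi r^{-1/2},\qquad N\cdot X\le C\psi r^{1/2}. \tag{5}$$

Next vary $(y,z)$ in the direction $(\xi,-2\langle\xi,e\rangle e)$, so that $y+z$ moves by a reflection of $\xi$. Take the trace against $N$. With $\delta^2=N(e,e)$ we have $|Ne|\le\delta$, and so
$$0\le4\delta^2\omega''\psi+4\delta|D\psi|+C\psi r^{1/2}.$$
Thus $\delta\le Cr^{1/2}$.

The compression $N'$ of $N$ to $e^\perp$ satisfies $|N-N'|\,|X|\le C\psi r^{-1/2}$. Diagonalize $N'$ in a basis $e_1,\dots,e_{n-1},e$, and let $R_i$ exchange $e_i$ and $e$. By (5),
$$(1-\delta^2)X(e,e)=\sum_{i<n}N'\cdot R_iXR_i-(n-2)\,N'\cdot X\ge-C\psi r^{-1/2}.$$
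For large $K$ this contradicts (4). ∎

A **barrier** for a solution $u$ at $x_0$ is a function $w\in C^2(\overline B)$, on a ball $B\ni x_0$ with closure in the domain of $u$, such that
$$D^2w\in\operatorname{Int}F^\infty\text{ on }\overline B,\qquad w<u\text{ on }\partial B,\qquad w(x_0)>u(x_0).$$

**Lemma 8.** *Given such a barrier, there are $\tau,C>0$ with the following property. Every solution $\tilde u\in C(\overline B)$ with $|\tilde u-u|<\tau$ is $C^{1,1}$ in $B_\tau(x_0)$, with $|D^2\tilde u|\le C$ there.*

*Proof.* Choose $\tau$ so that $\{w\ge u-2\tau\}$ is a compact subset of $B$ and $w>u+3\tau$ on $B_\tau(x_0)$. By Lemma 6, it suffices to estimate solutions $v$ of $G_\epsilon(D^2v)=0$ with $|v-u|<2\tau$, uniformly for small $\epsilon$.

Put $\eta=w-v$, $N=DG_\epsilon(D^2v)$ and $L=N\cdot D^2$. Lemma 7 gives $|Dv|\le K$ on $\{\eta>0\}$. By (2), (3) and compactness, there is $\delta>0$ such that, for small $\epsilon$,
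$$L\eta\ge-C\text{ everywhere},\qquad L\eta\ge0\text{ where }\lambda_{\min}(N)\le\delta. \tag{6}$$

Let $\theta=1/(4K^2)$. Consider a positive maximum of $\eta^{10}e^{\theta|Dv|^2/2}v_{\xi\xi}$ over $\{\eta>0\}$ and unit vectors $\xi$. At that point take $\xi=e_1$ and $D^2v=\operatorname{diag}(\lambda_1\ge\dots\ge\lambda_n)$. Then $N=\operatorname{diag}(\nu_1\le\dots\le\nu_n)$. Set
$$Q=\sum\nu_i\lambda_i^2,\qquad z_i=v_{11i}/\lambda_1,\qquad J=\{i:\nu_i>5\nu_1,\ \lambda_i>-\lambda_1/3\}.$$
The first-order condition is $z_i+10\eta_i/\eta+\theta v_i\lambda_i=0$. Differentiating the equation twice, and using the standard second-derivative formula for a concave invariant function, gives
$$\frac{Lv_{11}}{\lambda_1}\ge\frac2{\lambda_1}\sum_{i\in J}\frac{\nu_i-\nu_1}{\lambda_1-\lambda_i}v_{11i}^2\ge\frac65\sum_{i\in J}\nu_iz_i^2 .$$
The second-order condition therefore yields
$$0\ge\frac65\sum_{i\in J}\nu_iz_i^2-\sum_i\nu_i\Big(z_i^2+10\frac{\eta_i^2}{\eta^2}\Big)+\theta Q+10\frac{L\eta}\eta .$$

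For $i\in J$ we use $10\eta_i^2/\eta^2\le(z_i^2+\theta^2K^2\lambda_i^2)/5$. For $i\notin J$ we use $z_i^2\le200\eta_i^2/\eta^2+2\theta^2K^2\lambda_i^2$ and $\nu_i\le9Q/\lambda_1^2$. This gives
$$0\ge\Big(\frac\theta2-\frac C{\eta^2\lambda_1^2}\Big)Q+10\frac{L\eta}\eta .$$
So either $\eta\lambda_1\le C$, or $0<\theta Q/4\le-10L\eta/\eta$. In the second case (6) gives $\nu_1>\delta$, and then $\eta\lambda_1^2\le C$.

In both cases the maximum is bounded. Since $\eta>\tau$ on $B_\tau(x_0)$ and $\Delta v\ge0$, the lemma follows. ∎

If $F$ is strictly elliptic, a $C^{1,1}$ bound gives an interior $C^{2,\alpha}$ bound. Indeed, for some $\delta>0$ the solution satisfies $\min_{N\in\mathcal N,\,N\ge\delta I}(N\cdot D^2u-\beta(N))=0$ almost everywhere, and hence in the viscosity sense. This equation is concave and uniformly elliptic.

## 4. Proofs of Theorems 1 and 2

First observe that
$$\text{if }u(x_0)<u^\infty(x_0),\text{ then }u\text{ has a barrier at }x_0. \tag{7}$$
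This is trivial if $F^\infty$ contains all matrices. Otherwise, mollify $u^\infty$ on a slightly smaller ball, using Lemma 6 for $F^\infty$. Then add a small positive multiple of $|x|^2$ and subtract $(u^\infty-u)(x_0)/2$.

**Proof of Theorem 2.** By (7) and Lemma 8, $u$ is $C^2$ on $\{u<u^\infty\}$. If $u$ were $C^2$ near a contact point, it would be a lower test function for $u^\infty$ with Hessian in $\operatorname{Int}F^\infty$. This is impossible, so the singular set is the contact set.

For the measure statement, note that solutions on $\overline B_2$ satisfy
$$\sup_{B_{3/2}}|u|\le C\|u\|_{L^1(B_2)}. \tag{8}$$
To see this, let $z$ maximize $(2-|x|)^n|u(x)|$ and put $\rho=(2-|z|)/2$. Then $|u|\le2^n|u(z)|$ on $B_\rho(z)$. By Lemma 7, $|u|\ge|u(z)|/2$ on $B_{c\rho}(z)$, and (8) follows.

At almost every $x_0$, the gradient $Du$ is differentiable in the $L^1$ sense. By Poincaré's inequality, there are affine functions $\ell_r$ such that the solutions
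$$u_r(x)=r^{-2}u(x_0+rx)-\ell_r(x)$$
converge in $L^1(B_2)$ to a quadratic $q$. By (8) and Lemma 7, they converge uniformly on $\overline B_1$. Hence $D^2q\in\partial F\subset\operatorname{Int}F^\infty$. For small $\epsilon$, and then small $r$, the function $q+\epsilon(\frac12-|x|^2)$ is a barrier for $u_r$ at $0$. So $u$ is $C^2$ near $x_0$. ∎

**Proof of Theorem 1.** We add a fifth equivalent condition:

5. *Every solution has a barrier at every point.*

Each of 1, 2 and 5 implies strict ellipticity. Indeed, suppose $N$ is active at $A$ and $Ne=0$ with $e\neq0$. Then $A+te\otimes e\in\partial F$ for all $t\ge0$. Let $q=\frac12\langle Ax,x\rangle$. The solutions $q$ and $q+|\langle e,x\rangle|$ violate 1 and 2. Also $q$ has no barrier $w$, since $N\cdot D^2w\le\beta(N)$ at an interior maximum of $w-q$.

*1 ⇒ 4.* When finite, $u^\infty$ is an $F$-supersolution. It differs from $u$ by Theorem 2, so $u<u^\infty$.

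*4 ⇒ 5.* This is (7).

*5 ⇒ 3.* By Lemma 7, the solutions on $B_1$ with $|u|\le M$ form a compact set under locally uniform convergence. Lemma 8 and a finite covering give a uniform $C^{1,1}$ bound on $\overline B_{2/3}$. This gives the $C^{2,\alpha}$ bound.

*3 ⇒ 2.* This follows by scaling.

*2 ⇒ 1.* Let an upper semicontinuous subsolution $u$ touch a lower semicontinuous supersolution $v\ge u$ at $x_0$. Let $B$ be a small ball centred at $x_0$, and suppose $u<v$ somewhere on $\partial B$.

Insert continuous functions $u\le\varphi_1\le\varphi_2\le v$ on $\partial B$ with $\varphi_1\not\equiv\varphi_2$. The corresponding solutions satisfy $u\le u_1\le u_2\le v$, so they touch at $x_0$. Both are $C^2$. If $N(x)$ is active at $D^2u_2(x)$, then $N\cdot D^2(u_2-u_1)\le0$, and $N$ is locally uniformly positive definite. Hopf's maximum principle gives $u_1\equiv u_2$, a contradiction.

Hence $u=v$ near $x_0$, and the contact set is both open and closed. ∎

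## 5. Proof of Theorem 3(a)

Suppose $F$ is not regular. After scaling, there is a Lipschitz solution $u$ near $\overline B_2$ with no barrier at $0$. Let $B=B_1$. We will show that some $g_{k,\Lambda}$ is integrable near $0$.

**Step 1: a measure.** In $C(\overline B\times\mathcal N_0)\times C(\partial B)\times\mathbb R$, consider the subspace
$$\{(N\cdot D^2\phi(x),\ -\phi|_{\partial B},\ \phi(0)):\phi\in C^2(\overline B)\}.$$
By (2), it misses the open convex set $\{(f_1,f_2,t):f_1>\beta,\ f_2>-u,\ t>u(0)\}$. The Hahn–Banach theorem gives a functional that vanishes on the subspace and is positive on this set. It consists of nonnegative measures $\mu,\pi$ and a number $\theta\ge0$.

Testing with $\phi=1$ and $\phi=|x|^2$ gives $\theta=|\pi|=2|\mu|$. So we may normalize $\theta=1$. Approximating $\beta$ from above by continuous functions, we obtain
$$\int N\cdot D^2\phi\,d\mu=\int\phi\,d\pi-\phi(0),\qquad\int\beta\,d\mu\ge\int u\,d\pi-u(0). \tag{9}$$
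In particular $\beta$ is finite $\mu$-almost everywhere, and
$$\int(N\cdot D^2\phi-\beta(N))\,d\mu\le2\sup_B|\phi-u|. \tag{10}$$

**Step 2: estimates at scale $r$.** For $0<r<1$ and $\kappa\in C_c^\infty(B_1)$, write
$$u_r[\kappa](x)=\int u(x+ry)\kappa(y)\,dy.$$
Then $|Du_r[\kappa]|\le C$ and $|D^2u_r[\kappa]|\le C/r$. From here on, constants are independent of $r$.

Fix smooth radial probability kernels $\rho$ and $\tilde\rho$ in $B_1$, with $\tilde\rho>0$ on $\operatorname{supp}\rho$. By Lemma 6 and (10),
$$\varepsilon_r(x,N):=N\cdot D^2u_r[\tilde\rho](x)-\beta(N)\ge0,\qquad\int\varepsilon_r\,d\mu\le Cr. \tag{11}$$
Let $\kappa$ be supported in $\operatorname{supp}\rho$. Applying Lemma 6 to the nonnegative kernels $C\tilde\rho\pm\kappa$ gives
$$\Big|N\cdot D^2u_r[\kappa]-\beta(N)\int\kappa\Big|\le C\|\kappa\|_\infty\,\varepsilon_r. \tag{12}$$
Since $\partial_iu_r[\kappa]=-r^{-1}u_r[\partial_i\kappa]$ and $\int\partial_i\kappa=0$, it follows that
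$$\int|N\cdot D^2\partial_iu_r[\kappa]|\,d\mu\le C.$$
Now use the identity in (9) with $\phi=|Du_r[\kappa]|^2$. It gives
$$\int N\cdot(D^2u_r[\kappa])^2\,d\mu\le C.$$

Introduce the matrices $S^{pq}=D^2u_r[y_py_q\rho]$ and the quantity $M_r=\big(\sum_{p,q}N\cdot(S^{pq})^2\big)^{1/2}$, which is independent of the orthonormal basis. We have
$$\int M_r^2\,d\mu\le C,\qquad\sum_{p,q}S^{pq}_{pq}=\partial_r^2u_r[\rho],\qquad|\partial_ru_r[\rho]|\le C. \tag{13}$$

**Step 3: a point of $\Sigma$.** Choose $1\le k<n$ and $\delta>0$ so that the set
$$E=\{(x,N):\ \beta(N)>-\infty,\ \operatorname{rank}N=k,\text{ all nonzero eigenvalues of }N\text{ are}\ge\delta\}$$
has positive $\mu$-measure. For $(x,N)\in E$, use a basis in which $N=\operatorname{diag}(\nu,0)$ with $\nu\in\mathbb R^k$. Then $|S^{pq}_{ij}|\le CM_r$ whenever $i\le k$ or $j\le k$.

Let $y''=(y_{k+1},\dots,y_n)$ and $Z=\int|y''|^2\rho$. Put
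$$a_i=Z^{-1}\sum_{p>k}S^{pp}_{ii}\quad(i\le k),\qquad t=Z^{-1}\sum_{p,q>k}S^{pq}_{pq}.$$
If $k<n-1$, define $\gamma$ by $t+(n-k-1)\gamma=Z^{-1}\sum_{p,q>k}S^{pp}_{qq}$. Then
$$(a,t,\gamma,\dots,\gamma)\in\Sigma,\qquad|a|\le CM_r,\qquad|\gamma|\le C/r. \tag{14}$$

To verify the membership, first suppose that $u$ is a smooth subsolution. Apply (1) to $D^2u(x+ry)$ in a basis beginning with $e_1,\dots,e_k,y''/|y''|$. Replace the remaining diagonal entries by their mean, and average in $y$ against $Z^{-1}|y''|^2\rho$. The result is the point in (14), and it lies in $\Sigma$ by symmetry and convexity. The general case follows by mollifying $u$.

By (12),
$$0\le\nu\cdot a-\beta(N)\le C\varepsilon_r. \tag{15}$$
Exchanging $a_1$ and $t$ in (14) gives $\nu\cdot a+\nu_1(t-a_1)\ge\beta(N)$. Hence $t\ge-C(M_r+\varepsilon_r)$. Also $|Zt-\partial_r^2u_r[\rho]|\le CM_r$ by (13). Therefore
$$0\le t_+\le J_r:=Z^{-1}\partial_r^2u_r[\rho]+C(M_r+\varepsilon_r)\quad\text{on }E.$$
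Put $j(r)=\int_EJ_r\,d\mu\geq0$. The first term of $J_r$ has a bounded primitive in $r$. So (11) and (13) give
$$\int_0^1j(r)\,dr<\infty .$$

**Step 4: conclusion.** By Chebyshev's inequality, for each $r$ there is a point of $E$ at which
$$M_r\le C,\qquad\varepsilon_r\le Cr,\qquad J_r\le Cj(r).$$
At that point, (15) shows that $a'=a-s'\mathbf 1\in\partial\Sigma_k$ for some $0\le s'\le C_1r$. Put $s=C_1r$. By (14) and monotonicity,
$$(a'+s\mathbf 1,\ t_+,\ \Lambda/s,\dots,\Lambda/s)\in\Sigma,\qquad|a'|\le\Lambda,$$
with $\Lambda$ independent of $r$. Thus $g_{k,\Lambda}(C_1r)\le Cj(r)$. The lower semicontinuous function $g_{k,\Lambda}$ is therefore integrable near $0$. ∎

## 6. Proofs of Theorems 3(b) and 4

**Lemma 9.** *Let $U(x,y)$ be continuous near $0\in\mathbb R^k\times\mathbb R^{n-k}$, and $C^2$ with $D^2U\in F$ where $y\ne0$. Suppose that $q(x)=U(x,0)$ is $C^2$ and that $U\ge q+c|y|$ for some $c>0$. Suppose also that for each $x$ some $N(x)\in\mathcal N$, supported on $\mathbb R^k$, satisfies $N(x)\cdot D^2q(x)=\beta(N(x))$. Then some solution is not $C^1$.*

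*Proof.* No test function touches $U$ from above on $\{y=0\}$, so $U$ is a subsolution. Let $u\ge U$ be the solution on a small ball with boundary values $U$.

Mollifications $\tilde u$ of $u$ satisfy $N(x)\cdot D^2(\tilde u-q)\ge0$ on $\{y=0\}$. Apply the weak maximum principle in this plane and pass to the limit. This gives $u(x,0)\le q(x)$. Hence $u(0,y)\ge u(0,0)+c|y|$. ∎

**Proof of Theorem 3(b).** The function $h_a$ is finite, because $a+s\mathbf 1$ is interior to $\Sigma_k$. It is also nonincreasing. For $0<s\le1$, define
$$t(s)=s^{-1/2}\Big(1+3\int_0^1\frac{h_a(\sigma)\sqrt\sigma}{\sigma+s}\,d\sigma\Big).$$
Restricting the integral to $(0,s)$ shows that $t\ge h_a$. Fubini's theorem shows that $t$ is integrable. Moreover $\sqrt s\,t$ is nonincreasing and $|d(st)/ds|\le t/2$.

Define $s=s(r)$ by
$$r=\int_0^s\frac{d\sigma}{\sigma t(\sigma)}.$$
Then $r\le2/t$, $s'=st$ and $|s''|\le st^2/2$. Since $\int st^2\,dr=\int t\,ds<\infty$, we can define $\psi(r)$ by $\psi(0)=0$, $\psi'(0)=2$ and $\psi''=6st^2$.

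For $|x|<1$ and small $r=|y|$, put
$$U(x,y)=\tfrac12\sum_{i\le k}a_ix_i^2+|x|^2s(r)+\psi(r).$$
On a vector $(\xi,\eta)$ in the $(x,r)$ directions, the Hessian of the last two terms is
$$2s|\xi|^2+4s'\langle x,\xi\rangle\eta+(|x|^2s''+\psi'')\eta^2\ge s|\xi|^2+st^2\eta^2 .$$
The angular eigenvalues are $U_r/r\ge2/r\ge t$. Hence, for $y\neq0$,
$$D^2U\ge\operatorname{diag}(a+s\mathbf 1,st^2,t,\dots,t)\in F .$$
Apply Lemma 9 with $N=\operatorname{diag}(\nu,0)$, where $\nu$ is a normalized inner normal to $\Sigma_k$ at $a$. ∎

**Proof of Theorem 4.** One direction is Theorem 3(b). For the other, suppose that a solution $u$ has no barrier at $x_0$. We must show that $h$ is integrable.

Here solutions are convex and $F^\infty=\{A\ge0\}$. Let $\ell$ be a supporting affine function at $x_0$. If $u>\ell$ on a small sphere about $x_0$, then $\ell+\epsilon(1+|x|^2)$ is a barrier for small $\epsilon$. So $u=\ell$ on a segment.

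Subtract $\ell$, move the segment and rescale. We may then assume that $u\ge0$ is $K$-Lipschitz on $\{|x|<2,\ |y|<2\}\subset\mathbb R\times\mathbb R^{n-1}$, with $u(x,0)=0$.

Mollify at scale $\delta$ and average over $O(n-1)$. This gives a smooth convex subsolution $U(x,r)$, where $r=|y|$, with $0\le U(x,0)\le K\delta$ and $0\le U_r\le K$. Fix $\zeta\in C_c^\infty(-1,1)$ with $\int\zeta^2=1$, and set
$$\phi(r)=\int\zeta^2U_{xx}\,dx,\qquad m(r)=1+\int(\zeta^2+\zeta'^2)U_{rr}\,dx .$$
Then $\phi(0)\le C\delta$ and $\int_0^1m\le C$, with $C$ independent of $\delta$. By (1), convexity and monotonicity,
$$(\phi,\ m,\ K/r,\dots,K/r)\in\Sigma.$$
Since $U_{xr}^2\le U_{xx}U_{rr}$, we also have
$$\phi'=-2\int\zeta\zeta'U_{xr}\,dx\le2\sqrt{\phi m}.$$

Define $s(r)$ by $\sqrt{s(r)}=\sqrt{\phi(0)}+\int_0^r\sqrt m$. Then $\phi\le s$, $s'=2\sqrt{sm}$, $s(\delta)\le C\delta$ and $s(1)\ge1$. The definition of $h$ gives $h(s(r))\le\sqrt{m/s}+K/r$. Hardy's inequality gives
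$$\int_\delta^1\frac s{r^2}\,dr\le\frac{2\phi(0)}\delta+8\int_0^1m\le C .$$
Therefore, by the Cauchy–Schwarz inequality,
$$\int_{C\delta}^1h(s)\,ds\le\int_\delta^1\Big(2m+2K\frac{\sqrt{sm}}r\Big)dr\le C.$$
Let $\delta\to0$. ∎

## 7. Proof of Theorem 5

**The projections.** For $0\le j\le d$, let $W_j$ be the projection of $\operatorname{Int}\Sigma$ to $\mathbb R^{n-j}$, and let $P_j=\sum_ic_{i+j}\sigma_i$. For $j<d$,
$$P_j(a,t)=tP_{j+1}(a)+R_j(a),\qquad R_j(a)=P_j(a,0).$$
We claim that $W_j$ is a component of $\{P_j>0\}$, and that for $j<d$
$$W_j=\{(a,t):\ a\in W_{j+1},\ P_j(a,t)>0\}. \tag{16}$$

Assume that $W_j$ is such a component. Letting $t\to\infty$ gives $P_{j+1}\ge0$ on $W_{j+1}$. The inequality is strict because $P_{j+1}$ is a nonzero harmonic polynomial. Let $W$ be the component of $\{P_{j+1}>0\}$ containing $W_{j+1}$. The set $\{a\in W,\ t>-R_j(a)/P_{j+1}(a)\}$ is connected, lies in $\{P_j>0\}$ and contains $W_j$. So it equals $W_j$, and $W=W_{j+1}$. The claim follows by induction.

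In particular $W_d=\mathbb R^{n-d}$. Also $P_j(x\mathbf 1)$ is a positive multiple of $p^{(j)}(x)$. Hence for $j<d$ the root $x_j$ exists, and $x\mathbf 1\in W_j$ exactly when $x>x_j$. It follows that $x_0\ge\dots\ge x_{d-1}$.

**Strict inequalities imply regularity.** We prove, by downward induction on $j$, that
$$R_j<0\quad\text{on }\partial W_{j+1}. \tag{17}$$
This is vacuous for $j=d-1$. Note that (17) implies that $\overline W_j$ projects into $W_{j+1}$. By symmetry, all first derivatives of $P_j$ are then positive on $\overline W_j$.

Let $j\le d-2$. We have $R_j\le0$ on $\partial W_{j+1}$. Otherwise (16) would give a boundary point of $W_j$ at which $P_j>0$.

Suppose that $R_j$ vanishes somewhere on $\partial W_{j+1}$. The sum of the coordinates is bounded below on $\overline W_{j+1}$. So among these zeros we can choose $a$ to minimize the largest coordinate, and then the number of coordinates attaining it.

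Suppose that $a_1$ is a largest coordinate and $a_1>a_2$. By the induction hypothesis, near $a$ the boundary $\partial W_{j+1}$ is the smooth hypersurface $\{P_{j+1}=0\}$, and $\partial_2P_{j+1}>0$. Freeze the other coordinates. Both $P_{j+1}$ and $R_j$ are affine in the local coordinates $(a_1+a_2,\ a_1a_2)$. Along the zero line of $P_{j+1}$, the affine function $R_j$ is nonpositive and has an interior zero, so it vanishes identically. Decreasing $a_1$ along this line contradicts the choice of $a$.

Hence $a=x_{j+1}\mathbf 1$, and so $p^{(j)}(x_{j+1})=0$. Since $p^{(j)}$ is strictly increasing beyond $x_{j+1}$, this forces $x_j=x_{j+1}$, contrary to hypothesis. This proves (17).

The set $\partial\Sigma_k$ is nonempty only for $k=n-j-1$ with $0\le j\le d-2$, and then it equals $\partial W_{j+1}$. Any pair $a,t$ admitted in the definition of $g_{k,\Lambda}(s)$ satisfies $P_j(a+s\mathbf 1,t)\ge0$. For small $s$, (17) and compactness give
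$$Cst\ge tP_{j+1}(a+s\mathbf 1)\ge-R_j(a+s\mathbf 1)\ge c>0 .$$
So $g_{k,\Lambda}(s)\ge c/(Cs)$, and Theorem 3(a) applies.

**An equality gives a singular solution.** Let $j\le d-2$ be maximal with $x_j=x_{j+1}$. Translation along $\mathbf 1$ preserves the form of $P$, so we may assume $x_j=0$. Then $c_j=c_{j+1}=0$, and $c_i>0$ for $j+2\le i\le d$.

Let $k=n-j-1$, so that $0\in\partial\Sigma_k$. For small $s$, put $t=s^{-3/4}$ and $z=(s\mathbf 1,st^2)\in\mathbb R^{k+1}$. The numbers $Q_q=\sum_ic_{q+i}\sigma_i(z)$ satisfy
$$Q_j\ge c_{j+2}s^2t^2,\qquad Q_{j-1}\ge-C\ \ (\text{if }j\geq1),\qquad|Q_q|\le Ct .$$
Hence, for $0\le l\le j$ and small $s$,
$$P_{j-l}(z,\underbrace{t,\dots,t}_{l})=\sum_{i=0}^l\binom li t^{l-i}Q_{j-i}\ge t^l\big(c_{j+2}s^{1/2}-Cs^{3/4}\big)>0 .$$
Start from $s\mathbf 1\in W_{j+1}$ and apply (16) repeatedly. This gives $(s\mathbf 1,st^2,t,\dots,t)\in\Sigma$. Thus $h_0(s)\le s^{-3/4}$, and Theorem 3(b) applies. ∎

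## 8. A singularity not detected by $h_a$

The condition in Theorem 3(b) is not necessary for general $F$. Take $n=5$ and
$$\Sigma=\{\lambda:\ \sigma_1(\lambda)>0,\ \ \lambda_i+\lambda_j\ge1/\sigma_1(\lambda)\text{ for all }i\ne j\}.$$
Every $a\in\partial\Sigma_k$ has two entries with sum zero. So $h_a(s)\ge c/s$ for small $s$, and all the integrals in Theorem 3(b) diverge. Nevertheless, there is a solution that is not $C^1$.

Use cylindrical coordinates on $\mathbb R^3$, near a point with $(\varrho,z)=(1,0)$. Let $v=f(\varrho)e^z$, where
$$(f''+f'/\varrho)(f+f'/\varrho)=f'^2,\qquad f(1)=f'(1)=1 .$$
At the base point, $D^2v$ has eigenvalues $-1,1,\frac32$. Nearby, its two smallest eigenvalues are $\pm e^zf'/\varrho$. Let $T$ be the plane spanned by their eigenvectors, so that $\operatorname{tr}_TD^2v=0$.

Put $\phi=1+z+\chi(\varrho)$, with $\chi(1)=0$ and $\chi'=f'/(f+f'/\varrho)$. Then $D\phi\perp T$. At the base point $\chi'=\frac12$ and $\chi''=-\frac18$, so
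$$\operatorname{tr}_TD^2\phi=\tfrac12-\tfrac18\cdot\tfrac45=\tfrac25.$$

For $y\in\mathbb R^2$ and $r=|y|$, let $U=v+r\phi+2r^2$. Its Hessian consists of the eigenvalue $\phi/r+4$ and the block
$$\begin{pmatrix}D^2v+rD^2\phi&D\phi\\ D\phi^{\mathsf T}&4\end{pmatrix}.$$
At $r=0$ the plane $T$ is invariant under this block. At the base point the other two eigenvalues of the block exceed $1$, because $(\frac32-1)(4-1)>|D\phi|^2=\frac54$.

So near the base point, the two smallest eigenvalues of $D^2U$ have sum $r\operatorname{tr}_TD^2\phi+O(r^2)\ge r/3$, while $\Delta U\ge3/(4r)$. Hence $D^2(2U)\in F$ for $y\ne0$. Lemma 9 applies to $2U$, with $k=3$ and $N$ equal to half the projection onto $T$.
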